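\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\def\O{{\mathcal O}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\fm{\mathfrak m}
\def\fb{\mathfrak b}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
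\DeclareMathOperator{\dv}{div}

\title{Local Picard groups over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a geometrically normal local domain essentially of finite type over a field $k$ and a nonzero proper ideal $I$, we construct a ring of the same kind, with the same $I$-adic completion, whose class group is generated by the canonical class and the height one primes containing $I$. This extends a theorem of Brevik and Nollet on complex hypersurfaces with a base locus. The field $k$ is arbitrary, and the main case is that of a surface over a finite field. It follows that (1) every normal Gorenstein singularity over a perfect field has the completion of a unique factorization domain essentially of finite type, and (2) the class groups of the algebraic models of a normal surface singularity over a finite field are exactly the subgroups containing the canonical class.
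\end{abstract}

\maketitle

\section{Introduction}

The completion of a normal local ring does not determine its class group, so one can try to remove divisor classes by changing a variety while keeping its singularity. Brevik and Nollet do this for complex hypersurfaces. If $Y\subset\P^N_\C$ lies properly on a normal hypersurface, then the local class groups of a very general hypersurface of high degree containing $Y$ are generated by the codimension two components of $Y$ \cite[Theorem 1.1]{BN1}. We show that local rings with this property exist over every field and for every normal singularity.

Call a ring \emph{geometric} over $k$ if it is a geometrically normal local domain essentially of finite type over $k$. When $k$ is perfect, these are just the local rings of normal varieties.

\begin{thm}\label{main}
Let $k$ be any field, $A$ a geometric ring over $k$, and $I\subset A$ a nonzero proper ideal. Then there are a geometric ring $B$ over $k$, an ideal $I_B\subset B$, and compatible $k$-isomorphisms $B/I_B^j\cong A/I^j$ for all $j$, such that $\Cl B$ is generated by the canonical class $\omega_B$ and the height one primes containing $I_B$.
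\end{thm}

The canonical class cannot be left out, since its image in the class group of the completion does not depend on $B$. It vanishes for hypersurfaces, and there the ring $B$ can be embedded in the original ambient space.

\begin{thm}\label{hyp}
Let $k$ be any field, $Y\subset\P^N_k$ a closed subscheme and $o\in Y(k)$. Suppose that near $o$ the scheme $Y$ lies properly on a geometrically normal hypersurface $X_0$. Then there is a hypersurface $X\subset\P^N_k$ containing $Y$, normal at $o$, such that $\widehat\O_{X,o}\cong\widehat\O_{X_0,o}$ and $\Cl\O_{X,o}$ is generated by the supports of the codimension two components of $Y$.
\end{thm}

Over a countable field there may be no very general hypersurface, so this is an existence statement. In contrast to \cite{BN1}, it gives no control of the degree of $X$ or of its singularities away from $o$.

A \emph{model} of a complete local $k$-algebra $R$ is a geometric ring $B$ with a $k$-isomorphism $\widehat B\cong R$. We regard $\Cl B$ as a subgroup of $\Cl R$. Parameswaran and Srinivas found factorial models for isolated complete intersection singularities, and asked about Gorenstein singularities in general \cite{PS}. Parameswaran and van Straten found, for every normal surface singularity, a model whose class group is generated by $\omega$ \cite{PvS}. Brevik and Nollet treated nonisolated hypersurface singularities \cite[Theorem 1.2]{BN1} and then complete intersections of dimension at least three \cite{BN2}. All of this is over $\C$. Heitmann's construction \cite{He} applies in any characteristic, but does not give rings essentially of finite type. Taking $I$ to be the maximal ideal in Theorem \ref{main} gives the following.

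\begin{thm}\label{ufd}
Let $R$ be the completion of a geometric ring over any field. Then $R$ has a model which is a UFD if and only if $\omega_R\cong R$. In particular it has one if it is Gorenstein.
\end{thm}

Srinivas asked which subgroups of $\Cl R$ are class groups of models \cite[Question 3.1]{Sr}. Over $\C$ all subgroups occur for rational double points \cite[Theorem 1.3]{BN1}. For complex hypersurfaces, and for complex complete intersections of dimension at least three, every finitely generated subgroup of a group that occurs also occurs \cite{BN3}. Part (b) below answers the closing question of \cite{BN1} for isolated singularities, over every field.

\begin{thm}\label{subgroups}
Let $R$ be the completion of a geometric ring over any field $k$, and let $G\subset\Cl R$ be finitely generated.
\begin{enumerate}
\item[(a)] $G$ is the class group of a model if and only if it contains $\omega_R$ and is contained in the class group of some model.
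\item[(b)] If $R$ is an isolated singularity, then $G$ is the class group of a model if and only if it contains $\omega_R$.
\end{enumerate}
If $k$ is finitely generated over its prime field, no other subgroups occur.
\end{thm}

Every complete normal local $\F_q$-algebra of dimension two with residue field $\F_q$ has a model \cite[Theorem 3.8]{Ar}, so this settles Srinivas' question for all such rings.

Our proof begins as in \cite{PvS}: we project to a hypersurface and perturb its equation. Section \ref{plane} uses this to reduce Theorem \ref{main} to finding a plane curve with small Picard group in a linear system over a function field. Section \ref{NL} finds such a curve using monodromy, which we compute by Katz's method of moments \cite{Kz}, together with Chebotarev's theorem or, as in \cite{Te}, Hilbert's. Over $\overline\F_p$ there is a parity obstruction to avoid; for instance, the Tate conjecture forces smooth surfaces of even degree in $\P^3$ to have even Picard number (see the introduction to \cite{Ji}).

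For a surface singularity over $\F_q$, these arguments give a model only after extending the residue field to a large $\F_{q^m}$. The main new step, in Section \ref{finite}, brings it back to $\F_q$. By arithmetic duality, the smallness of the Picard group over $\F_{q^m}(t)$ produces torsors that are nontrivial at a single place. We move the curve and its torsors together, as a zero-cycle on a parameter curve, until that place has degree one. We then know nothing about the rank of the new Picard group, but reciprocity confines its image in the local class group.

We write $p$ for the characteristic when it is positive. For a Hilbert set we always mean a separable one.

\section{Coordinate changes and general divisors}

\subsection{Coordinate changes}
The first lemma is a form of Tougeron's implicit function theorem \cite{To}. It plays the role of Ruiz' lemma in \cite{BN1}.

\begin{lem}\label{coord}
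Let $P$ be a localization of $R[z_1,\dots,z_N]$ with $R$ noetherian, let $t,f\in P$, and let $J(f)$ be the ideal generated by the $\partial f/\partial z_i$. Let $\widehat P$ be the $t$-adic completion. For any $g\in t^2((f)+J(f)^2)\widehat P$ there is an $R$-automorphism of $\widehat P$, congruent to the identity modulo $t^2$, carrying $(f)$ to $(f+g)$.
\end{lem}

\begin{proof}
After dividing $f+g$ by a unit, we may assume $g=\nabla f^{T}a\nabla f$ for a matrix $a$ with entries in $t^2\widehat P$. Write $f(z+h)=f+\nabla f^Th+h^Tq(h)h$ and try $h=u\nabla f$. It suffices to solve the matrix equation $u+u^Tq(u\nabla f)u=a$, and iteration gives a solution with entries in $t^2\widehat P$. The substitution $z\mapsto z+h$ induces the identity on the $t$-adic graded ring, so it is an automorphism.
\end{proof}

Two local $k$-algebras, each with a nonunit called $t$, are \emph{$t$-equivalent} if there is a $k$-isomorphism of their $t$-adic completions preserving the ideal $(t)$. For excellent rings, reducedness and geometric normality can be checked on these completions, and normalization commutes with completing. So a local ring essentially of finite type which is $t$-equivalent to a geometric ring is geometric.

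\subsection{General choices}
We need substitutes for Bertini's theorem that work over finite fields. One is Hilbert's irreducibility theorem in the following form \cite[Proposition 13.4.1]{FJ}. Let $D$ be a polynomial ring in at least one variable over a field, or an infinite finitely generated field. Then every Hilbert subset of $(\Frac D)^N$ meets every set $\lambda_0+\delta D^N$ with $\delta\ne0$. The other is the next lemma.

\begin{lem}\label{avoid}
Let $S$ be the local ring of $\A^s_k$ at the origin, $s\ge2$, and let $Z\subset\A^N_S$ be closed of codimension $\ge2$. There are $\lambda_0\in S^N$ and $0\ne\delta\in S$ such that $\lambda^{-1}(Z)$ has codimension $\ge2$ in $\Spec S$ for every $\lambda\in\lambda_0+\delta S^N$.
\end{lem}

\begin{proof}
Choose coprime $\phi_1,\phi_2\in S[\lambda_1,\dots,\lambda_N]$ vanishing on $Z$. The ideal they generate contains a nonzero $c\in S'=S[\lambda_1,\dots,\lambda_{N-1}]$. After substituting an element of $S$ for $\lambda_N$, any common prime factor $\pi$ divides $c$. For each $\pi\mid c$ one of the $\phi_i$ is nonzero modulo $\pi$, so it has finitely many roots $\lambda_N$ in $S'/\pi$. Since $s\ge2$, some $w\in\fm_S$ is divisible by none of these $\pi$. Its powers are distinct modulo each $\pi$, so putting $\lambda_N=w^j$ with $j\gg0$ keeps the $\phi_i$ coprime. By induction we find $\lambda_0$ such that $\mathfrak c=(\phi_1(\lambda_0),\phi_2(\lambda_0))$ lies in no prime of height $\le1$. Take $0\ne\delta\in\fm_S\mathfrak c$ and apply Nakayama's lemma.
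\end{proof}

In the next two lemmas $(A,\fm)$ is a geometric ring of dimension $n\ge2$ with residue field finite over $k$.

\begin{lem}\label{params}
Let $0\neq x_1\in\fm$ and let $\eta$ be a nonzero rational $1$-form. There is a system of parameters $x_1,\dots,x_n$ such that $\eta\wedge dx_2\wedge\dots\wedge dx_n\ne0$ and $dx_2,\dots,dx_{n-1}$ are linearly independent at every height one prime.
\end{lem}

\begin{proof}
Take a system of parameters $x_1,z_2,\dots,z_n$, and elements $u_j\in\fm\cdot(x_1,z)$ whose differentials generate $\Omega_{A/k}$ away from $\fm$. Put $x_i=z_i+\sum_j\mu_{ij}u_j$. For any $\mu_{ij}\in A$ we get a system of parameters. With the $\mu_{ij}$ regarded as independent constants, the first condition is the nonvanishing of a nonzero polynomial in $\mu$. Since $A$ is smooth in codimension one, the independence fails only on a subset of $\Spec A[\mu]$ of codimension $\ge2$.

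If $k$ is infinite, take general $\mu_{ij}\in k$. If $k$ is finite, put $\mu_{ij}=\lambda_{ij}^p$ with $\lambda_{ij}\in S=k[x_1,z]_{(x_1,z)}$, so that $d\mu_{ij}=0$. The ring $A$ is a localization of a finite extension of $S$, so we can apply Lemma \ref{avoid} to the closure of the image of the bad subset in $\Spec S[\lambda]$. The resulting coset is Zariski dense, so the first condition can also be met.
\end{proof}

\begin{lem}\label{prime}
For a nonzero proper ideal $I\subset A$ there is $t\in I$ with $dt\ne0$ such that $\dv t-\dv I$ is zero or a prime divisor.
\end{lem}

\begin{proof}
Choose nonzero $a,b\in I$ with $\min(\dv a,\dv b)=\dv I$. Adding a multiple of $a$ to $b$, we may assume $d(a/b)\ne0$. By Lemma \ref{params} there is a system of parameters $a,z_2,\dots,z_n$ such that $\Frac A$ is finite and separable over $k(z)(a/b)$. By Hilbert's theorem there is $\lambda\in z_2k[z]$ such that the place $a/b=\lambda$ is inert in $\Frac A$. Put $t=a-\lambda b$. Then $t,z_2,\dots,z_n$ is a system of parameters, so every height one prime containing $t$ defines a place of $\Frac A$ over $k(z)$. At these places $\dv t-\dv I$ is the divisor of zeros of $a/b-\lambda$, which is prime. Finally, multiply $t$ by a unit to make $dt\ne0$.
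\end{proof}

\begin{rmk}\label{reduction}
Theorem \ref{main} passes to localizations at primes containing $I$, and is trivial in dimension one. So we may assume that $A$ is as above, and choose $t$ by Lemma \ref{prime}. It is then enough to find a geometric ring $B$ such that
\begin{equation}\label{goal}
B\text{ is $t$-equivalent to }A\quad\text{and}\quad\Cl B[1/t]=\langle\omega\rangle .
\end{equation}
Indeed, $I$ corresponds to an ideal $I_B$ under $A/t\cong B/t$, and the components of $\dv t$ correspond, with their multiplicities. By (\ref{goal}) these components and $\omega_B$ generate $\Cl B$. At most one of them does not contain $I_B$. It has multiplicity one in $\dv t$, so it can be omitted.
\end{rmk}

\section{Plane models}\label{plane}

In this section we translate (\ref{goal}) into a problem about plane curves.

\begin{defn}\label{system}
Let $K$ be a field, $\Sigma\in\A^2_K$ a closed point with separable residue field, and $\infty=(1:0:0)$. Let $W$ be the blow-up of $\P^2_K$ at $\Sigma$ and $\infty$, and let $H$ be the class of a line. Put $L=dH-2E_\Sigma-E_\infty$, with $d$ so large that $L-100H$ is very ample. Sections of $L$ are polynomials in $x,y$ of degree $\le d$. A section is \emph{nodal} if its plane curve has ordinary nodes along $\Sigma$ and is smooth elsewhere. A \emph{nodal system} consists of such $W$ and $L$, a nodal section $f$, and a basis $g_1,\dots,g_r$ of $H^0(W,L)$. We write
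\[
f_b=f+\textstyle\sum b_ig_i,\qquad C_b=\{f_b=0\}\subset W .
\]
\end{defn}

The number $100$ is only a convenient bound. If $f_b$ is nodal, then $C_b$ is a smooth geometrically connected curve with the rational point $\infty$.

Let $A$ and $t$ be as in Remark \ref{reduction}. Let $S$ and $P$ be the localizations at the origin of the polynomial rings $k[t,x_2,\dots,x_{n-1}]$ and $k[t,x_2,\dots,x_{n-1},x,y]$, and let $K=\Frac S$. In $P$, the ideal $J$ is formed using all $n+1$ variables. A \emph{vertical prime} is a prime element of $S$ not associated to $t$. There are none if $n=2$.

\begin{prop}\label{model}
There are $f_0\in S[x,y]$ and a nodal system over $K$ with $f,g_i\in S[x,y]$ such that
\begin{enumerate}
\item[(a)] the normalization of $P/(f_0)$ is $t$-equivalent to $A$, and $f-f_0$ and the $g_i$ lie in $t^2((f_0)+J(f_0)^2)P$;
\item[(b)] for every $b\in S^r$, every vertical prime remains prime in $P/(f_b)$.
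\end{enumerate}
\end{prop}

\begin{proof}
We use the following criterion three times. A polynomial over a field is absolutely irreducible if, for some positive weights, its leading form is $\alpha x^i+\beta y^j$ with $\alpha\beta\ne0$ and $\gcd(i,j)=1$.

\smallskip
\emph{Step 1: a family of curves.} Apply Lemma \ref{params} with $x_1=t$ and $\eta=dt$, and let $X$ be the normalization in $\Frac A$ of the line $\P^1_S$ with coordinate $x_n$. By Zariski's main theorem $A=\O_{X,o}$ for a closed point $o$.

We may assume that the curve $X_K$ is geometrically integral. To see this, generate $\Frac A$ by a root of a separable monic irreducible polynomial $h(y)$ over $R=k[t,x_2,\dots,x_n]$, with discriminant $\delta$. For suitable large $j$, the criterion shows that $h+t^2\delta^2x_n^j$ is absolutely irreducible in $K[x_n,y]$. By Lemma \ref{coord}, the normalizations of the two hypersurfaces have isomorphic $t$-adic completions over $R$. Replace $A$ by the corresponding local ring of the second one. The conclusions of Lemma \ref{params} persist, as they can be checked on the completion.

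Let $X^\circ\subset X[1/t]$ be the open set where $\Omega_{X/S}$ is locally generated by two elements. It contains every height one prime of $A[1/t]$.

\smallskip
\emph{Step 2: projection.} Choose a high power of an ample line bundle on $X$, with sections $s_0,s_1,s_2$ such that $o$ is the only common zero of $s_1,s_2$ on the closed fiber and $s_0(o)\ne0$. Let $u_j$ generate its sections over $S$, and let $\phi_\lambda$ be the map to $\P^2_S$ given by the sections $s_i+t\sum_j\lambda_{ij}u_j$. Write $N$ for the number of parameters. For every $\lambda\in S^N$ this is a finite morphism, and $o$ is the only point over the origin.

Over $S[1/t]$ these three sections are arbitrary, and we may assume that they can be prescribed on any subscheme of length four in a fiber. Two given points of a fiber are identified under two conditions on $\lambda$. Ramification imposes two conditions at a smooth point of a fiber, and one condition at any other point of $X^\circ$. Hence for general $\lambda\in K^N$, the map $\phi_\lambda$ is an isomorphism onto its image over $\phi_\lambda(X_K^\circ)$, except for finitely many ordinary nodes, all in $\A^2$. The variety
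\[
\mathcal I=\{(\xi,\xi',\lambda):\xi\ne\xi'\in X_K,\ \text{the values at $\xi,\xi'$ have rank}\le1\}
\]
is irreducible of dimension $N$ and dominates $\A^N_K$. So for $\lambda$ in a Hilbert set the nodes form one closed point $\Sigma$, with separable residue field.

Suppose $n\ge3$, and consider the constructible subset of $\A^N_{S[1/t]}$ over which infinitely many geometric points of the fiber of $X^\circ$ are base points, ramification points, or identified with another point of $X$. By the count above, it does not contain the generic point of any fiber over $\Spec S[1/t]$. It has codimension $\ge2$ in $\A^N_K$, because $\mathcal I\to\A^N_K$ is generically finite with irreducible source, and the incidence varieties of base points and of ramification have dimension $<N$. So its closure in $\A^N_S$ has codimension $\ge2$. By Lemma \ref{avoid} there is $\lambda\in S^N$ in our Hilbert set which avoids it at every vertical prime. If $n=2$, take any $\lambda\in S^N$ in the Hilbert set.

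Let $f_0$ be the affine equation of $\phi_\lambda(X)$. Then $A$ is the normalization of $P/(f_0)$, and $f_0\not\equiv0$ modulo $\fm_S$ because the fibers of $X$ are curves. Moreover $P[1/t]/(f_0)$ is smooth over $k$ at all height one primes other than $\Sigma$.

\smallskip
\emph{Step 3: allowed perturbations.} Let $\fb\subset S[x,y]$ consist of the polynomials lying both in $I_\Sigma^2\subset K[x,y]$ and in $((f_0)+J(f_0)^2)P[1/t]$. Since $\Sigma$ consists of ordinary nodes, $\fb K[x,y]=I_\Sigma^2$. The only prime of height $\le2$ containing $\fb$ is that of $\Sigma$. Choose $M\ge1$ with $t^M\fb\subset t^2((f_0)+J(f_0)^2)P$. Then (a) holds provided $f-f_0$ and the $g_i$ lie in $t^M\fb$.

\smallskip
\emph{Step 4: irreducible fibers.} Choose nonzero $a_1\in\fb\cap S[x]$ and $a_2\in\fb\cap S[y]$, and let $c$ be the product of their leading coefficients. Let $\pi$ be a vertical prime dividing $c$, with residue field $k(\pi)$. The ideal $\fb\,k(\pi)[x,y]$ has finite colength, so it contains polynomials in $x$ alone and in $y$ alone of all large degrees. By the criterion there is $h_\pi\in\fb$, divisible by the other prime factors of $c$, such that $f_0+t^Mh_\pi$ is irreducible over $k(\pi)$. For $d\gg0$ put
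\[
f'=f_0+t^M\sum_{\pi\mid c}h_\pi+t^Mc\,(x^ia_1+y^ja_2),
\]
where $\deg x^ia_1=d-1$ and $\deg y^ja_2=d$. This is a section of $L$. It is absolutely irreducible of degree $d$ at every point of $\Spec S[1/tc]$. The forms of degree $d$ which are not absolutely irreducible are a closed set, whose equations, evaluated at $f'$, therefore generate an ideal containing some $(tc)^e$. By Nakayama's lemma this ideal is unchanged if $f'$ is changed modulo $(tc)^{e+1}$. So every polynomial of degree $\le d$ congruent to $f'$ modulo $(tc)^{e+1}$ is irreducible over $k(\pi)$ for all vertical $\pi$.

Choose the basis $g_i$ in $t^M(tc)^{e+1}\fb$, and choose a nodal $f\in f'+\sum Sg_i$; nodal sections form a dense open set. For $b\in S^r$ we have $f_b\equiv f_0\not\equiv0$ modulo $\fm_S$, so $P/(f_b)$ is flat over $S$. Hence $P/(f_b,\pi)$ embeds in a localization of the domain $k(\pi)[x,y]/(f_b)$. This proves (b).
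\end{proof}

\begin{cor}\label{translate}
Let $b\in S^r$ with $f_b$ nodal, and let $B$ be the normalization of $P/(f_b)$. Then $B$ is geometric and $t$-equivalent to $A$. The group $\Cl B[1/t]$ is a quotient of $\Pic C_b$, in which $\Pic W$ has image $\langle\omega\rangle$.
\end{cor}

\begin{proof}
The first statement follows from (a) and Lemma \ref{coord}. By (b) every vertical prime has a prime divisor on $B$, so $\Cl B[1/t]=\Cl(B\otimes_SK)$. The ring $B\otimes_SK$ is a localization of the affine part of $C_b$. There $H$ and $E_\infty$ are trivial, and $\omega=-E_\Sigma$ by adjunction.
\end{proof}

\section{Picard groups of plane curves over function fields}\label{NL}

Fix a nodal system over $\kappa(t)$, where $\kappa$ is a finitely generated field. A parameter $b$ is \emph{minimal} if $f_b$ is nodal and $\Pic W\to\Pic C_b$ is bijective over $\kappa'(t)$ for every extension $\kappa'$ of $\kappa$ with $b\in\kappa'(t)^r$. For a finite field, a subscript $m$ denotes the extension of degree $m$.

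\begin{thm}\label{minimal}
Let $M\ge0$.
\begin{enumerate}
\item[(a)] Suppose $\kappa$ is infinite. There are a polynomial $D(t)$ over the prime field with $D(0)\ne0$ and a finite dimensional subspace of $(\kappa[t,1/D])^r$ in which the minimal parameters contain a Hilbert set.
\item[(b)] Suppose $\kappa$ is finite. For every $m\gg0$ there is a minimal $b\in(t^M\kappa_m[t]_{(t)})^r$ such that the Jacobian of $C_b$ over $\kappa_m(t)$ has finite Tate--Shafarevich group.
\end{enumerate}
\end{thm}

\subsection{A family of surfaces}
Choose a dense open set $\Theta\subset\P^1_\kappa\setminus\{0\}$ over which $\Sigma\cup\infty$ extends to a finite \'etale closed subscheme of $\P^2\times\Theta$. Let $\cW$ be its blow-up, and $\cW'$ the complement of the exceptional divisor. Shrink $\Theta$ so that $L-100H$ is very ample on each fiber, the $g_i$ give a basis of sections of $L$ on each fiber, and $f$ is regular. Choose a nonconstant polynomial $D$ over the prime field with all zeros in $\Theta$. What follows also applies if $f$ has poles along $D=0$.

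Let $\Omega$ be an effective divisor with support $\P^1\setminus\Theta$, and let $\Delta$ be the divisor of zeros of $D^e$. We take the multiplicities of $\Omega$ large, in particular at least $M$, and then take $e$ large. Our parameter space is the affine space
\[
\cB=H^0(\P^1,\O(\Delta-\Omega))^r .
\]
For $b\in\cB$ we regard $f_b$ as a section of $L(\Delta)$ on $\cW$. Forms of degree $100$ separate subschemes of the plane of length $101$, and $\deg(\Delta-\Omega)$ is large. So the following holds over $\bar\kappa$.

\begin{itemize}
\item[$(*)$] The restriction of $f_b$ can be prescribed arbitrarily on the disjoint union of a subscheme of $\cW'$ of length $\le100$ and the first order neighborhood of a point of $\cW$.
\end{itemize}

We are free to make a finite purely inseparable extension of $\kappa$, since this does not affect \'etale covers of open subsets of $\cB$.

\begin{lem}\label{family}
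Every $f_b$ with $b\in\cB$ is nodal. The surfaces $\{f_b=0\}\subset\cW$ extend to a proper flat family $\cX\to\cB$ of surfaces $X_b\to\P^1$, which is smooth over $\cB$ along the fibers over $\Omega$. Over $\bar\kappa$, the components of these fibers are restrictions of divisors on $\cX$, and their number is independent of $b$.
\end{lem}

\begin{proof}
Let $u$ be a uniformizer at a point of $\Omega$, and scale $f$ and the $g_i$ by the same power of $u$ so that $f$ is primitive there. On each standard chart of $\P^2_{\kappa(t)}$ we have $(f)+(f_x,f_y)^2=I_\Sigma^2$, and this ideal contains the $g_i$. So if $\Omega$ is large, Lemma \ref{coord} applies to the universal polynomial $f_b$. It shows that on each chart the family of plane curves is $u$-adically isomorphic to the constant family $\{f=0\}\times\cB$. In particular $f_b$ is nodal.

Over the perfect closure of $\kappa$, the surface $\{f=0\}$ is resolved by repeatedly normalizing and blowing up the reduced singular locus \cite{Li}. This process commutes with regular morphisms. Apply it to the family of plane curves over a neighborhood of $\Omega\times\cB$. Along $\Omega$ the result is, on each chart, formally the product of a smooth surface with $\cB$. Over a punctured neighborhood of $\Omega\times\cB$ it agrees with the family in $\cW$, and we glue the two.
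\end{proof}

Let $\rho$ be the rank of $\Pic W_{\bar\kappa(t)}$, so that the exceptional divisor of $\cW_{\bar\kappa}$ has $\rho-1$ components. Let $s$ be the number of geometric points of $\Omega$, and $\nu$ the total number of components of the fibers over them.

\begin{lem}\label{saturated}
There are a dense open set $\cB^\circ\subset\cB$ and a free group $\Lambda$ of rank $\rho+1+\nu-s$, consisting of classes of line bundles on the family over $\cB^\circ_{\bar\kappa}$, with the following property. For every geometric point $b\in\cB^\circ$ the surface $X_b$ is smooth with first Betti number zero, and $\Lambda\to\Pic X_b$ is injective with torsion-free cokernel. If this map is onto, then $b$ is minimal.
\end{lem}

\begin{proof}
On any geometric fiber of $\cW$, the singular members of $|L|$ form an irreducible proper subvariety. It contains all nonintegral members, while the general member singular at a given point of $\cW'$ is integral by Bertini's theorem. So the nonintegral members have codimension $\ge2$. By this and $(*)$, for general $b$ the surface $X_b$ is smooth, has integral fibers over $\Theta$, and meets each exceptional component of $\cW_{\bar\kappa}$ in an irreducible curve. We include these conditions in the definition of $\cB^\circ$.

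Now let $b$ be the generic point, $\Phi$ an algebraic closure of $\kappa(\cB)$, and $K_1=\bar\kappa(t,b_1(t),\dots,b_r(t))\subset\Phi(t)$. The curve $C_b$ is defined over $K_1$, where it is the generic fiber of the universal divisor in $W\times\A^r$ over $\bar\kappa(t)$. That divisor is an affine bundle over $W$, and its fibers over codimension one points of $\A^r$ are integral. Hence $\Pic(C_b/K_1)=\Pic W_{\bar\kappa(t)}$.

We claim that $K_1$ is algebraically closed in $\Phi(t)$. Up to a common factor in $\kappa(t)$, the $b_i$ are generic polynomials of positive degree. Let $\kappa_2$ be the algebraic closure of the field generated over $\kappa$ by their coefficients of degree $\ge2$. Then $K_2=\kappa_2K_1$ is a regular extension of $K_1$, and $K_2=\kappa_2(t,l_1,\dots,l_r)$, where $l_i=c_i+c_i't$ describes the generic line in $\A^{r+1}$. The preimage of the generic line in a connected \'etale cover of an open subset of $\A^{r+1}$ is geometrically irreducible \cite[\S6]{Jo}. So no proper finite separable extension of $K_2$ embeds in $\Phi(t)$ over $K_2$. If $h\in K_2$ is not a $p$th power, then its derivative in $\Phi(t)$ is $h_t+\sum c_i'h_{l_i}$. This is nonzero, as the $c_i'$ are algebraically independent over $K_2$. So $h$ is not a $p$th power in $\Phi(t)$, and the claim follows.

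Suppose that a class on $C_b$ over $\Phi(t)$ has a nonzero multiple coming from $W$. Multiplication by a nonzero integer has finite fibers on the Picard scheme of $C_b/K_1$, so the class is a point algebraic over $K_1$, hence a $K_1$-point. Since $C_b$ has a rational point, the class comes from $W$.

Let $\Lambda$ be the preimage of $\Pic W_{\bar\kappa(t)}$ in the Picard group of the geometric generic surface. We have shown that it is saturated. It is generated by divisors from $\cW$, a fiber, and the components over $\Omega$, all of which extend over $\cB^\circ_{\bar\kappa}$. As there is a section, the vertical classes form a free group of rank $1+\nu-s$. So $\Lambda$ is free of the stated rank.

It remains to have $\Pic(X_b)[\ell]=0$ and $\Lambda/\ell\hookrightarrow\Pic(X_b)/\ell$ for all primes $\ell$ and all $b\in\cB^\circ$. For $\ell\ne p$ this follows from the generic case, since $H^1(X_b,\mu_\ell)$ and $H^2(X_b,\mu_\ell)$ are locally constant. This also gives the vanishing of the first Betti number. For $\ell=p$ the condition is constructible, because multiplication by $p$ on the relative Picard scheme is of finite type \cite{Kl}. So it holds after shrinking $\cB^\circ$.

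If $\Lambda=\Pic X_b$, then the same is true over any larger algebraically closed field $\kappa'$. Dividing by the vertical classes shows that $\Pic W\to\Pic C_b$ is bijective over $\kappa'(t)$. For arbitrary $\kappa'$ take Galois invariants; the Galois group permutes the standard basis of $\Pic W$.
\end{proof}

\subsection{Monodromy}
Fix a prime $\ell\ne p$. The lattice $\Lambda$ contains a class of positive square, so it is nondegenerate by the Hodge index theorem. Let $V$ be its orthogonal complement in $H^2(X_b,\Q_\ell(1))$. This is an orthogonal local system on $\cB^\circ$.

\begin{lem}\label{monodromy}
If $\kappa$ is finite, then $\dim V\ge5$ and the geometric monodromy group is Zariski dense in $O(V)$.
\end{lem}

\begin{proof}
Let $\F_Q$ run over large extensions of $\kappa$ over which all the components above are defined. For $b\in\cB(\F_Q)$ let $N_b$ be the number of zeros of $f_b$ in $\cW'(\F_Q)$, and put
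\[
Z_b=\bigl(N_b-Q^{-1}\#\cW'(\F_Q)\bigr)/Q .
\]
Here $\#\cW'(\F_Q)=Q^3+(2-s)Q^2+O(Q)$. By $(*)$, the values of $f_b$ at any $100$ points are independent and uniformly distributed. So the moments of $Z_b$ of order $\le100$ are those of a normalized binomial variable, and tend to those of a standard Gaussian. By H\"older's inequality, the moments of order $\le98$ have the same limits when $b$ is restricted to $\cB^\circ$.

For $b\in\cB^\circ(\F_Q)$ let $T_b$ be the trace of Frobenius on $V$. Counting $X_b(\F_Q)$ in two ways gives
\[
Q^2+(\rank\Lambda+T_b)Q+1=N_b+(\nu+\rho-1)Q+O(Q^{1/2}),
\]
and hence $T_b=Z_b+O(Q^{-1/2})$. By Deligne's theorems \cite[3.3, 3.4]{De}, the geometric monodromy is reductive, and the upper limit of the mean of $T_b^j$ is the dimension of the invariants in $V^{\otimes j}$. For even $j\le98$ this dimension is therefore $1\cdot3\cdots(j-1)$. The case $j=98$ forces $\dim V\ge5$, and the case $j=8$ gives $105$, the value for $O(V)$. A reductive subgroup of $O(V)$ with $\dim V\ge5$ and the same eighth moment as $O(V)$ contains $SO(V)$ \cite[Theorem 1.4]{GuT}.

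By $(*)$, some geometric fiber $X_b$ has one ordinary double point, in $\cW'$, and no other singularity. Take a general line in $\cB$ through $b$; the total space over it is regular at this point. By the Picard--Lefschetz formula, valid also for $p=2$ \cite[Expos\'e XV]{SGA7}, the local monodromy contains a reflection. It fixes $\Lambda$, so it has determinant $-1$ on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
Every divisor class is fixed by an open subgroup of the Galois group. So by Lemma \ref{saturated}, a closed point $b\in\cB^\circ$ is minimal if no nonzero vector of $V_b$ has finite Galois orbit.

(a) The family, and all its properties used in Lemma \ref{monodromy}, spread out over a finitely generated normal ring with fraction field $\kappa$. Applying the lemma to a closed fiber shows that the image $\Gamma$ of $\pi_1(\cB^\circ)$ is Zariski dense in $O(V)$. The Frattini subgroup of the compact $\ell$-adic Lie group $\Gamma$ is open. So for $b$ in a Hilbert set the Galois group of $\kappa$ maps onto $\Gamma$ \cite[\S10.6]{Se}, and these $b$ are minimal.

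(b) We first arrange that $\dim V$ is even. Choose sections $g,g'$ of $L$ over $\kappa(t)$ such that $\{g=0\}\subset W$ is geometrically integral, and its only singularity is a rational node in $\cW'$ at which $g'\ne0$. These properties survive reduction at a closed point $w\in\Theta$ of large odd degree, with uniformizer $u$. Choose $b'\in\cB(\kappa)$, increasing $e$, such that $f_{b'}\equiv g+u^2g'$ modulo $u^3$. Now repeat the construction with $f_{b'}$ in place of $f$ and with $w$ added to $\Omega$. Using the same large $e$ for both, the new parameter space is an affine subspace of $\cB$.

A general member of this subspace has $\deg w$ ordinary double points as a member of the old family, one on each geometric fiber over $w$, and is otherwise smooth. Its minimal resolution has the same Euler characteristic as a smooth $X_b$, hence the same second Betti number, and it has $\deg w$ additional fiber components. Blowing up points of these fibers does not affect $\dim V$. So the two families have values of $\dim V$ differing by $\deg w$, and we use the one for which it is even.

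Only finitely many roots of unity have degree $\le\dim V$ over $\Q_\ell$. So the elements of $O(V)(\Q_\ell)$ with no root of unity as an eigenvalue form a Zariski open set, which is nonempty because $\dim V$ is even. By Lemma \ref{monodromy} it meets every coset of the geometric monodromy group. That group is $\ell$-adically open, as $\mathfrak{so}(V)$ is simple, so it has finite index in the arithmetic monodromy group. By Chebotarev's theorem, for every $m\gg0$ some $b\in\cB^\circ(\kappa_m)$ has Frobenius in this open set. Then $b$ is minimal, and $X_b$ satisfies the Tate conjecture over $\kappa_m$. The Tate conjecture for $X_b$ implies that the Jacobian of its generic fiber has finite Tate--Shafarevich group, by theorems of Artin, Tate and Milne (see \cite{Ul}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $k$ is infinite or $n\ge3$]
By Remark \ref{reduction} and Corollary \ref{translate}, we need a minimal $b\in S^r$ for the system of Proposition \ref{model}. This system is defined over $\kappa(t)$, where $\kappa=k_0(x_2,\dots,x_{n-1})$ and $k_0\subset k$ is finitely generated. If $\kappa$ can be taken infinite, scale a basis of the space in Theorem \ref{minimal}(a) so that it lies in $S^r$, and choose a point of the Hilbert set with coordinates in $k_0[x_2,\dots,x_{n-1}]$. Otherwise $n=2$ and $k$ is an infinite algebraic extension of the finite field $\kappa$. It then contains $\kappa_m$ for arbitrarily large $m$, and Theorem \ref{minimal}(b) applies.
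\end{proof}

\section{Surfaces over a finite field}\label{finite}

Now let $k$ be finite. Put $K=k(t)$, $F=k((t))$, $K_m=k_m(t)$ and $F_m=k_m((t))$, and let $v$ be the place $t=0$. Fix a nodal system over $K$. Let $U\subset\A^r_K$ be the open set where $f_b$ is nodal, and let $\cJ\to U$ be the relative Jacobian. Let $\Pi\subset\cJ(U)$ be the group of classes of degree zero that come from $\Pic W$.

\begin{thm}\label{descent}
Let $\cN\subset\cJ(F)$ be an open neighborhood, in the total space, of the origin of $\cJ_0$. Then there are a finite extension $K'$ of $K$ inside $F$ and a point $b\in U(K')$ with coordinates in $k[[t]]$ such that
\[
\cJ_b(K')\subset\Pi+\cN .
\]
\end{thm}

\subsection{Tools}
We use three facts about a Jacobian $J$.

\begin{enumerate}
\item[(i)] Over a local field $F$, the Tate pairing identifies $H^1(F,J)$ with the Pontryagin dual of $J(F)$ \cite[III, Theorem 7.8]{Mi}. In a family, the pairing of a torsor with a section is a class in $H^2(-,\G_m)$ of the base. If it vanishes at an $F$-point, it vanishes on a pointed \'etale neighborhood. In particular the pairing is locally constant.
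\item[(ii)] Over a global field, the local pairings of a global torsor with a global point sum to zero.
\item[(iii)] Conversely, if the Tate--Shafarevich group is finite, then every family of local torsors, almost all trivial, whose pairings with each global point sum to zero comes from a global torsor \cite{GT}.
\end{enumerate}

We also use Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB}. Given a smooth geometrically connected variety over a global field and a nonempty open set of its points at one place, there is a point over a finite extension in which that place splits completely, lying in the open set at every place above it.

Finally we need to approximate discs by algebraic curves. Fix $\rho>1$, a rational power of $|t|$. Let $R$ be the ring of power series in $\tau$ over $F$ that converge on $|\tau|\le\rho$, with its Gauss norm $|\cdot|_\rho$. It is a principal ideal domain. Let $\theta$ generate $k_m$ over $k$, with minimal polynomial $\varphi$, so that $R/(\varphi)=F_m$.

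\begin{lem}\label{disc}
Let $\cM$ be smooth and quasi-projective over $F[\tau]$, and let $\sigma\in\cM(R)$.
\begin{enumerate}
\item[(a)] Every $F_m$-point of the fiber $\tau=\theta$ close enough to $\sigma(\theta)$ is the value of an element of $\cM(R)$.
\item[(b)] Suppose that $\cM$ is defined over $K[\tau]$ and $\sigma(\theta)\in\cM(K_m)$. Then there are a geometrically connected affine curve $Y$ over $K$, \'etale over $K[\tau]$, a $K[\tau]$-morphism $Y\to\cM$, and $\sigma'\in Y(R)$ with the following properties: $\sigma'(\theta)$ is a $K_m$-point mapping to $\sigma(\theta)$, and $\sigma'(0)$ maps as close to $\sigma(0)$ as we wish.
\end{enumerate}
\end{lem}

\begin{proof}
By Jouanolou's device, replace $\cM$ by an affine scheme which is a torsor under a vector bundle on it. The section $\sigma$ lifts, with any prescribed lift at $\theta$. Embed $\cM$ in $\A^N$. The modules $\sigma^*\Omega_{\cM/F[\tau]}$ and $\sigma^*(I_\cM/I_\cM^2)$ are free, of ranks $c$ and $N-c$ say. Choose linear forms $\lambda=(\lambda_1,\dots,\lambda_c)$ over $R$ whose differentials give a basis of the first. Since $K[\tau]$ is dense in $R$, we may take their coefficients in $K[\tau]$. Together with $N-c$ equations giving a basis of the second, they define a map $R^N\to R^N$ with invertible derivative at $\sigma$. By the inverse function theorem, $\lambda:\cM(R)\to R^c$ is a local homeomorphism at $\sigma$, and likewise for $F_m$-points at $\sigma(\theta)$. This gives (a).

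For (b), approximate $\lambda(\sigma)$ by some $h\in K[\tau]^c$ with the same value at $\theta$. Then $h=\lambda(\sigma')$ with $\sigma'$ near $\sigma$, and $\sigma'(\theta)=\sigma(\theta)$. Let $Y$ be the connected component, containing $\sigma'$, of the locus where $\{\lambda=h\}\subset\cM$ is \'etale over $K[\tau]$. Its field of constants lies in $F\cap K_m=K$.
\end{proof}

Let $\overline Y$ be the regular projective model of such a curve $Y$, and let $\partial=\overline Y\setminus Y$, with reduced structure. Let $\Pic(\overline Y,\partial)$ be the group of divisors on $Y$ modulo divisors of functions equal to $1$ on $\partial$. Its degree zero part is represented by the generalized Jacobian $\cG$, a smooth algebraic group. Write $y_0=\sigma'(0)\in Y(F)$, and write $z$ for the closed point $\sigma'(\theta)$, which has degree $m$. The important feature of the next lemma is that its hypothesis does not involve $Y$.

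\begin{lem}\label{norm}
Let $F'/F$ be finite Galois and let $\gamma\in F'$ have trace $1$. If $|\varphi/\tau^m-1|_\rho<|\gamma|^{-2}$, then $z-my_0\in\cG(F)$ is a norm from $\cG(F')$.
\end{lem}

\begin{proof}
Let $u\in1+\tau^{-1}F[\tau^{-1}]$ with $|u-1|_\rho<1$. Its zeros and poles lie in $|\tau|<\rho$, so we can define $\Psi(u)\in\cG(F)$ as the class of $\sigma'_*(\dv u)$. The same definition over $F'$ is compatible with norms, and $\Psi(\varphi/\tau^m)=z-my_0$.

We claim that $\Psi$ is continuous for $|\cdot|_\rho$. To check this we may replace $F$ by a finite separable extension and rescale $\tau$ so that $\rho=1$. Then $\overline Y_F$ is normal and $\partial_F$ is reduced. So neither $\Pic^0\overline Y_F$ \cite[9.2, Proposition 4]{BLR} nor $(\Res_{\partial_F/F}\G_m)/\G_m$ contains $\G_a$, and therefore $\cG_F$ has a N\'eron model, locally of finite type \cite[10.2, Theorem 2]{BLR}. The map $y\mapsto y-y_0$, composed with $\sigma'$, is a point of $\cG$ over $\O_F[[\tau]][1/t]$. Since $\O_F[[\tau]]$ is a filtered limit of smooth $\O_F$-algebras \cite{Po}, this point extends to the N\'eron model. It vanishes at $\tau=0$, so it is given by integral power series in the coordinates of the formal group. If $u$ has degree $\le e$ in $\tau^{-1}$, then $\Psi(u)$ is the formal sum of the values at the roots of $\tau^eu$. By symmetry, its coordinates are integral power series in the coefficients of $u$. So congruent $u$ have congruent $\Psi(u)$, whatever their degrees. This proves the claim.

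Put $w_0=\varphi/\tau^m-1$. In the completion of $\tau^{-1}F[\tau^{-1}]$ we have
\[
N_{F'/F}(1+\gamma w)=1+w+O(|\gamma w|_\rho^2).
\]
As $|\gamma|^2|w_0|_\rho<1$, successive approximation gives $w$ with $|w|_\rho\le|w_0|_\rho$ and $N_{F'/F}(1+\gamma w)=1+w_0$. Truncating $w$ shows that $z-my_0$ is a limit of norms. The norm $\Res_{F'/F}\cG_{F'}\to\cG_F$ is smooth, so the norms form an open, hence closed, subgroup.
\end{proof}

\subsection{Proof of Theorem \ref{descent}}\mbox{}

\emph{Step 1: local torsors.} Choose an open subgroup $\cN_0$ of $\cJ_0(F)$ contained in $\cN$. By (i), the group $\Pi+\cN_0$ is the annihilator of finitely many classes in $H^1(F,\cJ_0)$. We view these as one torsor $\alpha$ under $\mathcal A_0$, where $\mathcal A$ is a power of $\cJ$. Choose a finite Galois extension $F'/F$ over which $\alpha$ has a point, and $\gamma\in F'$ of trace $1$.

For a finite separable extension $E/K$, consider the abelian scheme
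\[
\cM_E=(\Res_{E/K}\mathcal A_E)/\mathcal A
\]
over $U$. It classifies pairs consisting of an $\mathcal A$-torsor and a point $\xi$ of it after tensoring with $E$: to such a pair one assigns the difference between $\xi$ and a local section. The universal torsor $\cT$ on $\cM_E$ has a point over every field containing $E$. Translation by a point of $\Res_{E/K}\mathcal A_E$ moves $\xi$ and leaves the torsor unchanged. Define $\cM_{F'}$ over $U_F$ in the same way.

The torsor $\alpha$ underlies an $F$-point of $\cM_{F'}$ over $b=0$. By (i) and the implicit function theorem, this point extends to an analytic section $a$ over a ball $|b|\le\epsilon$ in $U_F$ with the following property: for every $b$ in the ball, over any finite extension of $F$, the torsor of $a(b)$ pairs trivially with $\Pi$.

\smallskip
\emph{Step 2: a solution over $K_m$.} Choose $M'>0$ with $|t|^{M'/3}<|\gamma|^{-2}$, and then $M$ with $|t|^{M-M'}\le\epsilon$. Take $m\gg0$ with $m\equiv1$ modulo $[F':F]\deg\Sigma$, and take $\beta\in(t^Mk_m[t]_{(t)})^r$ as in Theorem \ref{minimal}(b). The point $\Sigma$ remains a single point over $K_m$, so $\cJ_\beta(K_m)$ is the image of $\Pi$. By (iii) there is a torsor $T$ under $\mathcal A_\beta$ over $K_m$ which is isomorphic to the torsor of $a(\beta)$ over $F_m$, and is trivial at all other places of $K_m$.

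By Weil's bound for primes in arithmetic progressions (see \cite[\S5]{Wa}), for $m\gg0$ there is an irreducible $\varphi\in k[\tau]$ with $\deg(\varphi-\tau^m)\le2m/3$. Let $\theta$ be a root. Expanding $\beta$ in the basis $\theta,\dots,\theta^m$ gives $b(\tau)\in K[\tau]^r$ of degree $\le m$, with coefficients of size $\le|t|^M$, such that
\[
b(0)=0,\qquad b(\theta)=\beta .
\]
Put $\rho=|t|^{-M'/m}$. Then $|b|_\rho\le\epsilon$, and $|\varphi/\tau^m-1|_\rho\le|t|^{M'/3}<|\gamma|^{-2}$. In particular $a(b(\tau))\in\cM_{F'}(R)$.

\smallskip
\emph{Step 3: a curve joining $T$ to $\alpha$.} The pair $a(\beta)$ gives an $F'$-point $\xi$ of the variety $\Res_{K_m/K}T$. Choose a separable extension $E_0/K$ with $E_0\otimes_KF=F'$, and apply Moret-Bailly's theorem over $E_0$. We obtain an extension $E/K$ such that $E\otimes_KF$ is a product of copies of $F'$, and a point $\xi_1\in T(E\otimes_KK_m)$ all of whose components are as close to $\xi$ as we wish. By Lemma \ref{disc}(a), applied to the zero section of the pullback of $\Res_{F'/F}\mathcal A_{F'}$ along $b(\tau)$, we may assume that each component of $\xi_1-\xi$ is the value at $\theta$ of a section over $R$.

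Map $a(b(\tau))$ to $\cM_E$ using the diagonal $F'\to E\otimes_KF$, and translate it by these sections. The result is $\sigma\in\cM_E(R)$, lying over $b(\tau)$, such that $\sigma(\theta)$ is the $K_m$-point $(T,\xi_1)$ and the torsor of $\sigma(0)$ is $\alpha$. Apply Lemma \ref{disc}(b) to the pullback of $\cM_E$ along $b(\tau)$. The class of the torsor is locally constant on the $F$-points of the fiber over $0$. So we obtain a curve $Y$, with a map $b:Y\to U$ and an $\mathcal A$-torsor $\cT$, such that
\[
\cT_z=T,\qquad b(y_0)=0,\qquad\cT_{y_0}\cong\alpha .
\]
By Lemma \ref{norm} and the congruence on $m$, the class of $z-y_0$ in $\Pic(\overline Y_F,\partial)$ is a norm from $F'$.

\smallskip
\emph{Step 4: moving $z$.} For a place $w$ of $K$, call an effective divisor on $Y_{K_w}$ \emph{neutral} if $\cT$ has a section over it. As $\cT$ is smooth, this depends only on the support. It is an open condition in families of divisors, because the Weil restriction of $\cT$ along a finite flat morphism is smooth. The divisor $z$ is neutral at every $w\ne v$.

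Take $e\gg0$ with $e\equiv1$ modulo $[F':F]$. Then $ez-y_0$ is the norm of a class of large degree in $\Pic(\overline Y_{F'},\partial)$. By Riemann--Roch, the effective divisors on $Y_{F'}$ in this class form an affine space, and have no common point. A general $F$-point of the Weil restriction of this space gives a divisor $Z'$ disjoint from $y_0$ and from its own Galois conjugates. The residue fields of its norm $N(Z')$ then contain $F'$, and so contain $E$. Thus $N(Z')$ is neutral. Putting $\mathcal H=H^0(\overline Y,\O(ez-\partial))$, we have found
\[
h_v\in1+\mathcal H\otimes_KF\quad\text{with}\quad\dv h_v+ez=y_0+N(Z').
\]

Fix a basis of $\mathcal H$, and a finite set $\mathcal S\ni v$ of places outside of which the following hold. The curve $\overline Y$ has a flat projective model; $\cT$ extends to a torsor under an abelian scheme on the complement of the closure of $\partial$; and the basis elements are regular and vanish along that closure. Choose $w_0\notin\mathcal S$ which splits completely in $E$. By strong approximation there is $h\in1+\mathcal H$ which is close to $h_v$ at $v$, is close to $1$ at the other places of $\mathcal S$, and has integral coordinates outside $\mathcal S\cup\{w_0\}$. Consider the effective divisor $Z=\dv h+ez$ on $Y$.
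\begin{itemize}
\item At $w\in\mathcal S\setminus\{v\}$ it is close to $ez$, so it is neutral.
\item At $w_0$ every divisor is neutral, since $E\subset K_{w_0}$.
\item Outside $\mathcal S\cup\{w_0\}$ its closure misses the closure of $\partial$. So it is neutral by Lang's theorem and Hensel's lemma.
\item At $v$ it is the disjoint union of a reduced $F$-point $y$ close to $y_0$ and a neutral divisor.
\end{itemize}
Let $K'\subset F$ be the residue field of the closed point of $Z$ under $y$. Then $\cT_y$ is a torsor over $K'$ which is trivial at every place except the one given by $K'\subset F$.

\smallskip
\emph{Step 5: reciprocity.} By (ii), every point of $\cJ_{b(y)}(K')$ pairs trivially with $\cT_y$ over $F$. Now consider the pairs $(y',x)$ with $y'\in Y(F)$ and $x\in\cJ_{b(y')}(F)$ such that $x$ pairs trivially with $\cT_{y'}$ but $x\notin\Pi+\cN$. They form a closed set by (i). Its image in $Y(F)$ is closed because $\cJ\to U$ is proper, and it misses $y_0$ by the choice of $\alpha$. So it misses $y$ if $h$ is close enough to $h_v$. We may also assume $|b(y)|\le1$, and then $b(y)$ is the required point. \qed

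\begin{proof}[Proof of Theorem \ref{main} when $k$ is finite and $n=2$]
Use the nodal system of Proposition \ref{model}, and let $g$ be the genus of its curves. Let $\cN\subset\cJ(F)$ consist of the classes $Z-2g\cdot\infty$ on the curves $C_b$, $b\in U(F)$, where $Z$ is effective of degree $2g$ and has no geometric point with $|x|<1$ and $|y|<1$. The relative Abel--Jacobi map is smooth in degree $2g$, so $\cN$ is open. It contains the zero section.

Take $K'$ and $b$ from Theorem \ref{descent}. Put $S'=K'\cap k[[t]]$, and let $B$ be the normalization of the local ring of $S'[x,y]/(f_b)$ at the origin. The ring $S'$ is essentially of finite type over $k$ and has completion $k[[t]]$. So Lemma \ref{coord} applies, and Corollary \ref{translate} holds for $B$ with the same proof.

Let $B^*$ be defined like $B$, with $k[[t]]$ in place of $S'$. The divisors defining $\cN$ do not specialize to the origin, so they are trivial on $B^*[1/t]$. Every class in $\Pic C_b$ is therefore a multiple of $\omega$ in $\Cl B^*[1/t]$. Thus every class of $B$ is, in $\Cl B^*$, a combination of $\omega$ and of components of $\dv t$. These components come from $B$, since $B/t=B^*/t$. The map $\Cl B\to\Cl B^*$ is injective by faithful flatness, so (\ref{goal}) holds.
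\end{proof}

\section{Applications to local Picard groups}

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $\O=\O_{\P^N,o}$, with affine coordinates $z_1,\dots,z_N$ centered at $o$. Let $\mathfrak a\subset\O$ be the ideal of $Y$. Apply Theorem \ref{main} to $A=\O_{X_0,o}$ and $I=\mathfrak aA$. We lift the surjection $\O\to A/I^2\cong B/I_B^2$ to a surjection $\O\to B$.

Choose lifts $w_i\in B$ of the $z_i$. Then $B$ is a localization of a ring $\Gamma=k[w_1,\dots,w_N,\iota_1,\dots,\iota_s]$ of dimension $N-1$, with $\iota_j\in I_B^2$. Let $\iota$ run through $\iota_1,\dots,\iota_s,w_N$. As in Noether normalization, a substitution $w_i\mapsto w_i-\iota^{e_i}$ for $i<N$ makes $\iota$, and the previous $w_i$ with $i<N$, integral over the new ring $k[w_1,\dots,w_{N-1}]$. The first $s$ substitutions only change the lifts, and we accompany the last by the same change of the coordinates $z_i$. Now $\Gamma$ is finite over $k[w_1,\dots,w_{N-1}]$.

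At each point over the origin other than the closed point of $B$, one of $w_N,\iota_1,\dots,\iota_s$ is nonzero. By prime avoidance we can add an element of $(\iota_1,\dots,\iota_s)$ to $w_N$ so that it is nonzero at all these points. Then $B$ is finite over $\O$, and $\O\to B$ is onto by Nakayama's lemma.

The kernel is a height one prime $(f)\subset\mathfrak a$, and $\mathfrak aB=I_B$ by Nakayama's lemma again. So $\omega_B$ is trivial, and the height one primes containing $I_B$ are the codimension two components of $Y$ through $o$. Multiplying $f$ by a unit of $\O$, we may take it to be the equation of a hypersurface containing all of $Y$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ufd} and \ref{subgroups}]
We may assume $\dim R\ge2$. The canonical module commutes with completion, so the class group of every model contains $\omega_R$. Conversely, suppose that $\omega_R\in G\subset\Cl A$ for a model $A$, with $G$ finitely generated. Every nonzero class of $A$ contains a prime divisor: write $A$ as a localization of a geometric ring at a closed point, and apply Lemma \ref{prime} there to a divisorial ideal of the opposite class. So $G$ is generated by height one primes $\mathfrak p_1,\dots,\mathfrak p_s$. Apply Theorem \ref{main} with $I=\fm\cap\mathfrak p_1\cap\dots\cap\mathfrak p_s$. Then $B$ is a model of $R$, and the height one primes containing $I_B$ extend to the ideals $\mathfrak p_iR$. Hence $\Cl B=G$. This proves Theorem \ref{subgroups}(a), and the case $G=0$ is Theorem \ref{ufd}.

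If the singularity is isolated, every rank one reflexive $R$-module is locally free on the punctured spectrum, so it comes from the henselization of $A$ \cite[Th\'eor\`eme 3]{El}. Finitely many such modules come from a single pointed \'etale neighborhood, whose local ring is again a model. So (b) follows from (a). Finally, a normal variety over a finitely generated field has finitely generated class group \cite{Ka}.
\end{proof}

The ground field cannot simply be replaced by $\Z$.

\begin{ex}
The normal hypersurface ring $R=\Z_p[[y,z]]/(py-z^2)$ is not the completion of any excellent UFD $B$. Indeed, the radical of $pB$ would be principal and would extend to the radical $(p,z)$ of $pR$. That ideal is not principal, because $R/(p,z)$ is regular and $R$ is not.
\end{ex}

This obstruction disappears if the primes over $p$ are put in the base locus. In dimension two, what our method then lacks is a number field analogue of Theorem \ref{minimal}(b).

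\begin{ques}
Let $A$ be a normal local domain of mixed characteristic $(0,p)$, essentially of finite type over $\Z$. Is there a ring $B$ of the same kind, with the same $p$-adic completion, such that $\Cl B[1/p]$ is generated by the canonical class?
\end{ques}

\end{document}
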